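\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fw}{\mathfrak w}
\newcommand{\eps}{\epsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}}

\begin{document}
\title{Non-oscillation of geodesics on singular algebraic varieties}
\author{Claude}
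\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a geodesic of finite length on the regular part of a real or complex algebraic variety meets every semialgebraic set during finitely many intervals of time. The dimension and the singularities are arbitrary, and the geodesic need not minimize length. At its end point, its coordinates belong to every maximal Hardy field. The result allows reflections and diffractions. In particular, a billiard trajectory in a semialgebraic table has finitely many collisions in finite time.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and a simple form of the result}

A geodesic of a real analytic manifold is an analytic curve, so it crosses an analytic hypersurface finitely often during a compact interval of time. On the regular part of a singular variety, a geodesic may reach the singular locus in finite time. This argument says nothing about how it arrives.

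\smallskip
Describing such geodesics is one of the motivations of Grandjean's monomialization of the inner metric of a real surface singularity \cite{G}. His normal form refines the quasi-isometric one of Hsiang \& Pati \cite{HP}, which was extended to threefolds in \cite{BBGM}. A quasi-isometric model cannot decide how geodesics behave. For example, the metric $dr^2+(r\,d\varphi-dr)^2$ on the punctured plane is semialgebraic and quasi-isometric to the Euclidean one, and its geodesics ending at the origin are logarithmic spirals.

\smallskip\noindent
{\bf Oscillation Problem.} {\em Can a geodesic of the inner metric of a variety spiral, or otherwise oscillate, as it runs into the singular locus?}

\smallskip
Geodesics reaching a singular point were described by Melrose \& Wunsch for conic metrics \cite{MW}, and by Grandjean \& Grieser \cite{GG} and Grieser \& Lye \cite{GL} for classes of cusps. For general singularities, Bernig \& Lytchak proved that shortest paths have a limit of secants \cite{BL}. The parallel question for gradient trajectories was studied in \cite{KMP,GS}, and proofs of their non-oscillation are presented in the recent preprints \cite{N1,N2}. Geodesics raise a further difficulty. Their equation is conservative, and those which narrowly miss the tip of a cusp do wind around it arbitrarily often \cite{GL}.

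We solve the problem for all algebraic varieties.

\begin{theorem}\label{thm:simple}
Let $M\subset\R^N$ be a semialgebraic $C^2$ submanifold with the induced metric, for instance the regular part of a real algebraic variety, or of a complex projective variety with its Fubini--Study metric. Let $\gamma:(0,t_0]\to M$ be a unit speed geodesic. Then

i) $\gamma^{-1}(Y)$ is a finite union of points and intervals, for every semialgebraic set $Y$;

ii) $\dot\gamma$ has a limit at $0$, and $\gamma$ has finite total curvature;

iii) the germs at $0^+$ of the coordinates of $\gamma$ belong to every maximal Hardy field.
\end{theorem}

The full statement, Theorem \ref{thm:main}, concerns geodesics of a stratified set. They may bounce off a stratum, glide along it or be diffracted by it, like the rays which carry singularities of waves \cite{V}.

\begin{corollary}\label{cor:billiard}
In a semialgebraic billiard table of any dimension, with arbitrary corners and cusps, a trajectory of finite length has finitely many collisions.
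\end{corollary}

Finiteness of collisions is known for convex obstacles (see \cite{BFK,BI}), and for analytic walls meeting transversally \cite{Ba}; see also \cite{AB} for gliding along one analytic obstacle. It fails for some convex tables of class $C^2$ \cite{Ha}. We do not treat subanalytic sets, because our last step uses a theorem on algebraic differential equations.

\medskip
The proof uses no resolution of singularities. Section \ref{sec:setting} states the three theorems on which it relies. Sections \ref{sec:regular} and \ref{sec:field} construct a vector field which follows a moving stratification and almost never contracts; its role is like that of Graf's vector field in many-body scattering \cite{Gr}. Section \ref{sec:energy} deduces that the motion is damped in suitable moving frames, and builds a Lyapunov function in the manner of {\L}ojasiewicz and Kurdyka \cite{K}. Section \ref{sec:leading} shows that every approximation of $\gamma$ in a maximal Hardy field can be improved, unless it is exact. Section \ref{sec:main} shows that improvements without end would contradict the theorem of Aschenbrenner, van den Dries \& van der Hoeven on maximal Hardy fields. The statements above are deduced in Appendix \ref{app}.

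\section{Setting -- Hardy fields, preparation and selection theorems}\label{sec:setting}

Let $\cS$ be a finite partition of $\R^N$ into semialgebraic $C^1$ submanifolds.

\begin{definition}\label{def:geod}
An {\em $\cS$-geodesic} is a Lipschitz curve $\gamma$, with $|\dot\gamma|=1$ almost everywhere, such that $\dot\gamma$ has locally bounded variation and the vector measure $d\dot\gamma$ is normal, at $|d\dot\gamma|$-almost every $t$, to the piece of $\cS$ containing $\gamma(t)$.
\end{definition}

We fix an $\cS$-geodesic $\gamma$ on $(0,t_0)$ with $\gamma(0^+)=0$. The variation of $\dot\gamma$ is not assumed finite near $0$. For a locally Lipschitz vector function $v(t)$,
\begin{equation}\label{eq:basic}
d\,\tfrac12|\dot\gamma-v|^2=-\la\dot\gamma-v,\dot v\ra\,dt-\la v,d\dot\gamma\ra ,
\end{equation}
and the last term vanishes if $v(t)$ is always tangent to $\cS$ at $\gamma(t)$.

\step{Hardy fields.}
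We fix a maximal Hardy field $H$ of germs at $0^+$, and write $f\preceq g$, $f\prec g$, $f^\dagger$ for $f=O(g)$, $f=o(g)$, $\dot f/f$. The field $H$ contains $\R(t)$, is real closed, and is closed under $\exp$, $\log$ and primitives. It contains the solutions of $\ddot g=ag$ when $a\in H$ and $a\ge-1/(4t^2)$ (see \cite{Ro,ADH2}). A germ is {\em integrable} if its primitives are bounded. If $\phi$ is not integrable, l'Hospital's rule gives
\begin{equation}\label{eq:int}
f\preceq1\ \Longrightarrow\ \dot f\prec\phi\ \text{ and }\ \dot f\preceq\phi\,|f|^{1/2}.
\end{equation}

\begin{theorem}[\cite{ADH1,ADH2}]\label{thm:ADH}
Let $x$ lie in a valued field extension of $H$ and have no best approximation in $H$. Let $P\neq0$ be a differential polynomial over $H$. There are $a,g\in H$ with $g\asymp x-a$, and a non-integrable $\phi_0\in H$, with the following property. When $P(a+gY)$ is written in terms of the derivation $\phi_0^{-1}d/dt$, its constant term is $\succ$ all its other coefficients.
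\end{theorem}

Indeed $H$ is $\omega$-free and newtonian \cite{ADH2}, so it has no proper immediate differentially algebraic asymptotic extension \cite[14.5.2]{ADH1}. By \cite[11.4.8]{ADH1}, no $P$ vanishes at $(H,x)$ in the sense of \cite[Section 11.4]{ADH1}. Thus $P(a+gY)$ has Newton degree $0$ for suitable $a,g$, which is the assertion.

If $\cO$ is a convex subring of a real closed field, a maximal subfield of $\cO$ is real closed and maps onto the residue field. We call it a {\em field of representatives}.

\step{Preparation.}
A {\em list} is a finite set of semialgebraic functions, not necessarily continuous.

\begin{theorem}[\cite{Pa,LR,Mi}]\label{thm:prep}
For a list $\cF'$ in the variables $(a,x)\in\R^m\times\R$, there is a Nash cell decomposition such that, on each cell with open fibres, each $f\in\cF'$ is zero or equals
\[
A(a)\,|x-b(a)|^{i}\;U\big(A_1(a)|x-b(a)|^{i_1},\dots,A_l(a)|x-b(a)|^{i_l}\big).
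\]
Here $A,A_j,b$ are semialgebraic, the graph of $b$ misses the cell, the exponents are rational, the arguments of $U$ are bounded, and $U$ is positive and analytic near the closure of their range.
\end{theorem}

The {\em centres} of $\cF'$ are $0$, the functions $b$, and the walls of the cells. The {\em scales} are $1$, the non-zero distances between centres, and the functions $|A|^{-1/i}$, $|A_j|^{-1/i_j}$ for non-zero exponents. Suppose that $b$ is the centre nearest to $x$, up to a factor $2$. For any other centre $\tilde b$ we have $|x-\tilde b|\asymp\max(|x-b|,|b-\tilde b|)$. Expanding around $b$, we get
\begin{equation}\label{eq:prep}
f=M\cdot U(M_1,\dots,M_l).
\end{equation}
Each of $M,M_j$ is a function of $a$ or, up to sign, a power of $|x-b|/k$ for a scale $k$. The $M_j$ are bounded and $U$ is as before. Hence there are a list $\cF$ in $a$ and a constant $C$ such that
\begin{equation}\label{eq:static}
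|\delta f/f|\le C\Big(\big|\delta(x-b)/(x-b)\big|+\max_{g\in\cF}|\delta g/g|\Big)
\end{equation}
for every vector $\delta$ tangent to the cell, with the convention $0/0=0$. The same holds for a derivation $\delta$ of a real closed field over $\R$.

\begin{theorem}[Shvartsman \cite{Sh}]\label{thm:sel}
Assign an affine subspace of $\R^N$ to each point of a metric space. If every subset with at most $2^{N+1}$ points has a selection with Lipschitz constant $\lambda$, then the whole space has one with constant $C(N)\lambda$.
\end{theorem}

The next lemma is a uniform version of the basic property of Mostowski's stratifications \cite{Mo}; compare \cite{NV,HY}.

\begin{lemma}\label{lem:strat}
Given a semialgebraic family of finite partitions of $\R^N$, there is a semialgebraic family of stratifications refining them, with closed skeleta $0\in X_0\subset\dots\subset X_N=\R^N$, and a constant $C$ with the following property. Put $d_k=\dist(\cdot,X_k)$. Each vector $v$ tangent to $X_k\setminus X_{k-1}$ at $q$ extends to a vector field tangent to all strata, with Lipschitz constant at most $C|v|/d_{k-1}(q)$.
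\end{lemma}

\begin{proof}
Suppose $X_N,\dots,X_k$ are built, and take a cell decomposition of the total space compatible with them. Let $a$ be the parameter. Consider tuples $(a,q,x_1,x_2,\dots)$ with $2^{N+1}$ points $x_j$, and the list of all differences of coordinates of the points. Lift the vector $\delta a=0$, $\delta q=v$ one coordinate at a time, by the rule $\delta(x-b)=0$. By \eqref{eq:static} there is a list $\cF$ in $(a,q)$ such that, if $v$ is tangent to its cell and $|\delta f|\le\lambda|f|$ on $\cF$, then the vectors $v,\delta x_j$ are tangent to the cells and $C\lambda$-Lipschitz. Theorem \ref{thm:sel} gives a global field, which we cut off outside $B(q,d_{k-1}(q)/2)$.

It remains to choose $X_{k-1}$ so that $|\nabla f|\le C|f|/d_{k-1}$ on $X_k\setminus X_{k-1}$. Cut $X_k$ into graphs of bounded slope over coordinate planes, and prepare $f$ in each of their $k$ variables $y_i$. Then $|\partial_if|\le C|f|/|y_i-b|$. Put into $X_{k-1}$ the closure of all fibres of cells of dimension less than $k$, and of the frontiers of the others. The segment from $y_i$ to $b$ leaves the cell, so $d_{k-1}\le C|y_i-b|$.
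\end{proof}

\section{Regular curves of parameters}\label{sec:regular}

\noindent{\bf Some notations.}
In Sections \ref{sec:regular}--\ref{sec:energy} the objects are sequences, and the index is omitted. Limits and the symbols $O$, $o$ refer to a fixed non-principal ultrafilter. An estimate proved for every sequence of points is therefore uniform. We work on intervals $J$ of bounded length, with variable $s$ and derivative $'$. We are given numbers $\eps\to0^+$ and a {\em precision} $\sigma$ with $\eps^2\le\sigma=O(1)$.

\begin{definition}
A $C^2$ function $f$ on $J$ is {\em regular} if $f\equiv0$, or if $f$ has no zero and $\Lambda=\log|f|$ satisfies
\begin{align*}
\mathrm{(R1)}\quad&\Lambda'=-\eps\Lambda+o(1),\qquad \Lambda''=o(1)(1+\eps|\Lambda|),\\
\mathrm{(R2)}\quad&|\Lambda'|+|\Lambda''|=o(1)\,\sigma\,e^{|\Lambda|/2}.
\end{align*}
We define {\em tame} by replacing $\mathrm{(R1)}$ with $\Lambda',\Lambda''=O(1)$. A curve $a:J\to\R^m$ is {\em $\cF$-regular} if $f\circ a$ is regular for each $f$ in the list $\cF$.
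\end{definition}

The model is a power of $t$, with $s=\log t$ and $\eps=1/|\log t|$. {\em Sufficiently regular} means $\cF$-regular for a list that depends only on $\cS$. Lists always contain the coordinates and the indicator functions of the cells in use. If $f$ is regular and bounded, then $f',f''=o(\sigma)$. If the coordinates of a vector $y$ are regular, then
\begin{equation}\label{eq:law}
y'=-\eps\log|y|\cdot y+o(|y|).
\end{equation}

\begin{lemma}\label{lem:ext}
For a list $\cF'$ in $(a,x)$ there are a list $\cF$ and $\alpha\in(0,\frac12]$ such that the following holds for every $\cF$-regular curve $a$, every $s_0\in J$ and every $x_0\in\R$.

i) There is $x(s)$ with $x(s_0)=x_0$ such that $(a,x)$ is $\cF'$-regular. The same is true for tame curves.

ii) Let $b$ be the centre nearest to $x_0$ at time $s_0$, let $d=|x_0-b|>0$, and let $k$ be a scale for which $l=\log(d/k)$ has least modulus. We may replace $x$ by $b+(x-b)e^{\delta(s-s_0)}$, for any $\delta=o(\min(1,\sigma e^{\alpha|l|}))$.
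\end{lemma}

\begin{proof}
Put into $\cF$ the functions $f(a,b(a))$, the functions of $a$ occurring in \eqref{eq:prep}, and small powers of all quotients of scales. If $x_0=b$, take $x=b$. Otherwise take $x=b\pm ke^{l(s)}$, where
\[
l(s)=l\ \text{ if }|l|\le\eps^{-1/2},\qquad l(s)=l\,e^{-\eps(s-s_0)}\ \text{ otherwise}.
\]
For ii) add $\delta(s-s_0)$ to $l(s)$. Then $l(s)$ satisfies (R1). Since $\sigma\ge\eps^2$, also $|l'|+|l''|=o(\sigma)e^{\alpha|l|}$.

For any scale $\tilde k$ put $m=|x-b|/\tilde k=(k/\tilde k)e^{l(s)}$. By the choice of $k$, both $|l|$ and $|\log(k/\tilde k)|$ are at most $3|\log m|+o(1)$. So finitely many given powers of $m$ are regular, if $\alpha$ and the powers in $\cF$ are small enough. In particular a bounded $m$ changes by $o(1)$, and an unbounded one stays unbounded. Hence $b$ remains nearest up to a factor $2$, and $x$ crosses no wall. In \eqref{eq:prep} the factor $M$ is regular, and $\log U$ is bounded with two derivatives $o(\sigma)$. Thus $f$ is regular. For tame curves take $l(s)$ constant.
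\end{proof}

We use this lemma repeatedly to extend a regular curve through finitely many given points. Semialgebraic relations recorded in the list persist along the extension.

\section{An expanding vector field tangent to the strata}\label{sec:field}

Let $a=(c,\rho,\xi,E)\in\R^N\times\R_{>0}\times\R^N\times\R$. Apply Lemma \ref{lem:strat} to the partition of $z$-space generated by $(\cS-c)/\rho$ and the set $\rho\la\xi,z\ra=E$. Write $T_z$ for the tangent space of the stratum through $z$, and put $d_{-1}=\infty$. Fix a compatible cell decomposition of $(a,z)$-space.

Along a curve $a(s)$ inside one cell, a velocity at $(s,z)$ is {\em admissible} if it agrees modulo $T_z$ with that of a curve $z(\cdot)$ such that $(a,z)$ stays in one cell. The admissible velocities form a translate of $T_z$. We take precision $1$, and work in any fixed ball centred at $0$.

\begin{proposition}\label{prop:field}
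If $a$ is sufficiently regular, there is a continuous admissible field $u(s,z)=o(1)$ with two properties.

i) For $r=|y-x|$, we have $u(s,y)-u(s,x)\in-\eps\log r\cdot(y-x)+T_x+o(r)$.

ii) For each index, $u$ is a uniform limit of Lipschitz fields $u^h$, $h\to0$, such that along every Lipschitz curve $z(s)$ on a subinterval of $J$,
\[
\liminf_{h\to0}\int\Big\la z'-u^h,\frac{d}{ds}u^h\Big\ra\ge-o(1)\int(1+|z'|^2).
\]

If $a$ is sufficiently tame, there is a bounded admissible field which is $O(1)$-Lipschitz in $(s,z)$.
\end{proposition}

\begin{proof}
For the last assertion, pass tame curves through $2^{N+1}$ given points $(s_i,z_i)$, with the differences of their coordinates in the list. Their velocities form an $O(1)$-Lipschitz selection, and Theorem \ref{thm:sel} applies. The field vanishes at $0\in X_0$, so it is bounded.

\step{Step 1: a model field.}
Let $\chi$ be a smooth cut-off, equal to $1$ on $[0,1]$ and to $0$ beyond $2$. Let $\varphi_r$ be a mollifier supported in $B(0,r/2)$. Put
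\[
\psi_r=\tfrac12\sum_k\chi\Big(\frac{d_k}r\Big)\Big(1-\chi\Big(\frac{d_{k-1}}r\Big)\Big)d_k^2,\qquad
u_r=\nabla(\psi_r*\varphi_r),\qquad \bar u=\eps\int_0^1u_r\frac{dr}r .
\]
Then $|D^ju_r|\le Cr^{1-j}$ for $j\le2$, and $\bar u=O(\eps)$. Fix $x$. When $d_k(x)<d_{k-1}(x)$, let $\Pi_k$ be the orthogonal projection onto the tangent space $T$ of $X_k$ at a point nearest to $x$. We claim that
\begin{equation}\label{eq:flat}
|Du_r(x)-(I-\Pi_k)|\le\delta(r)\ \text{ for }d_k(x)\le r<d_{k-1}(x),\qquad\int_0^1\delta(r)\frac{dr}r\le C .
\end{equation}
It suffices to treat $Cd_k\le r\le d_{k-1}/C$. Then $\psi_r=\frac12d_k^2$ on $B(x,r/2)$. Extend an orthonormal basis of $T$ by Lemma \ref{lem:strat}. On $B(x,10r)$ these fields are constant up to $O(r/d_{k-1})$, and their flows preserve $X_k$. So the slice $\Sigma=X_k\cap(x+T^\perp)\cap B(x,3d_{k-1}/C)$ is discrete, hence of bounded cardinality. Near $x$, the sets $X_k$ and $\Sigma+T$ agree up to $O(r^2/d_{k-1})$. On $B(x,r/2)$ we therefore have $|d_k-\dist(\cdot,x+T)|\le\delta r$, with
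\[
\delta=C\Big(\frac{d_k(x)}r+\frac r{d_{k-1}(x)}+\sum_{y\in\Sigma,\ |y-x|\le3r}\frac{|y-x|}r\Big).
\]
This gives \eqref{eq:flat}.

\step{Step 2: its increments.}
Let $r=|y-x|\le1$; for larger $r$ what follows is trivial. The scales below $r$ and the Taylor remainders at the scales above $r$ contribute $O(\eps r)$ to $\bar u(y)-\bar u(x)$. By \eqref{eq:flat},
\[
\bar u(y)-\bar u(x)=-\eps\log r\cdot(y-x)-\eps\sum_kl_k\Pi_k(y-x)+O(\eps r),
\]
where $0\le l_k\le\log^+\big(d_{k-1}/\max(d_k,r)\big)$. The terms with $d_{k-1}\le2d_k$ are $O(\eps r)$. Extend each other vector $\eps l_k\Pi_k(y-x)$ from the nearest point of $X_k$, by Lemma \ref{lem:strat}. The extension is $O(\eps)$-Lipschitz, and its value at $x$ differs from that vector by $O(\eps r)$. Thus
\begin{equation}\label{eq:incr}
\bar u(y)-\bar u(x)=-\eps\log r\cdot(y-x)+\tau(x)+O(\eps r)
\end{equation}
for an $O(\eps)$-Lipschitz field $\tau$ tangent to all strata, depending on $x,y$.

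\step{Step 3: its time derivative.}
Put $m(r)=r(1+\eps|\log r|)$. Suppose that each $y\in B(x,3)$ has an admissible velocity within $Cm(|y-x|)$ of a vector $v$. Almost everywhere, $\partial_sd_k^2=-\la\nabla d_k^2,v^*\ra$ for any admissible velocity $v^*$ at the nearest point of $X_k$. Hence $(\partial_s+v\cdot\nabla)\psi_r=O(r\,m(r))$ on $B(x,r/2)$, and
\begin{equation}\label{eq:time}
\eps\int_0^1|(\partial_s+v\cdot\nabla)u_r(x)|\frac{dr}r=O(\eps).
\end{equation}
By Lemma \ref{lem:ext} and \eqref{eq:law}, this applies to the velocity of a sufficiently regular curve through $x$.

\step{Step 4: correction on finite sets.}
Take $2^{N+1}$ points $(s_i,x_i)$ and jointly regular curves $z_i$ through them. Put $\delta_i=z_i'-\bar u(s,z_i)$. Step 3 gives $\delta_i'=o(1)$. Call a family of functions $\tau_l(s)\in T_{z_l(s)}$ {\em small} if $\tau_l'=o(1)$ and $\tau_l-\tau_m=o(|z_l-z_m|)$. For each $i,j$ there is a small family with
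\[
\delta_j-\delta_i=\tau_j+o(|z_i-z_j|)\quad\text{at time }s_j .
\]
Indeed \eqref{eq:law} and \eqref{eq:incr} give its values at time $s_j$. We extend them by Lemma \ref{lem:ext}, listing their normal components and the quotients $|\tau_l-\tau_m|/|z_l-z_m|$.

Define small families $g^j$ inductively. Let $g^1=0$. For $j>1$, let $(s_i,x_i)$ be the earlier point nearest to $(s_j,x_j)$, and put $g^j=g^i-\tau$, with $\tau$ as above. The vectors $\zeta_j=(\delta_j+g^j_j)(s_j)$ satisfy $\zeta_j-\zeta_i=o(|s_i-s_j|+|x_i-x_j|)$. By induction and the triangle inequality this holds for all pairs. Moreover $\bar u(s_j,x_j)+\zeta_j$ is admissible.

\step{Step 5: conclusion.}
Theorem \ref{thm:sel} now gives an $o(1)$-Lipschitz field $\zeta(s,z)$ such that $u=\bar u+\zeta$ is admissible. Since $u(s,0)=0$, we have $u=o(1)$. Property i) follows from \eqref{eq:incr}. Also $|u(y)-u(x)|\le Cm(|y-x|)$, so \eqref{eq:time} holds with $v=u(s,x)$. For $u^h=\zeta+\eps\int_h^1u_r\,dr/r$ we obtain
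\[
\frac d{ds}u^h=\Big(\eps\int_h^1Du_r\frac{dr}r\Big)(z'-u)+o(1)(1+|z'|).
\]
The matrix is symmetric. It is at least $-C\eps$ by \eqref{eq:flat}, and its norm is $O(\log(1/h))$. Since $u-u^h=O(h)$, property ii) follows.
\end{proof}

\section{Energy in a moving frame}\label{sec:energy}

Given functions $c$, $\rho>0$, $\theta\ge1$ of $t$, we use the variables
\[
ds=\theta\,dt,\qquad z=(\gamma-c)/\rho .
\]

\begin{lemma}\label{lem:window}
Let $(c,\rho,\xi,E)$ be sufficiently regular with precision $1$, and let $\theta$ satisfy $\mathrm{(R1)}$. Suppose $\eps\log\rho\to-1$ and $\rho\theta+\rho|\xi|\le\rho^{-o(1)}$. Put
\[
p=\frac{\xi}{\rho\theta^2},\quad f=\frac{\ddot c-\xi}{\rho\theta^2},\quad V=\la p,z\ra-\frac E{\rho^2\theta^2},\quad q_0=1-\lim\eps\log\theta\in[0,1].
\]
Assume that $c$, $z$, $f$ and $\int_J|z'|^2$ are bounded, that $z'$ is continuous and bounded at the ends of $J$, and that $V$ is bounded at one end.

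i) Then $V$ is bounded at the other end.

ii) If $f=o(1)$, the increment of $\frac12|z'|^2+\frac{q_0}2|z|^2+V$ over $J$ is at most $-\frac13\int_J|z'|^2+o(1)$.
\end{lemma}

\begin{proof}
In the ultrapower of $\R$, consider the convex ring of sequences bounded by $e^{O(1/\eps)}$. Replace the values of $c,\rho,\xi,E$ at one time by their representatives, and extend these by Lemma \ref{lem:ext}. By (R1), the changes and their first two derivatives are smaller than every power of $\rho$. Now $\eps\log|g|$ is bounded for each non-zero $g$ in the list. So we may assume that the curve is also tame.

If $u$ is admissible, then $v=\dot c+\dot\rho z+\rho\theta u$ is tangent to $\cS$. Put $w=z'-u$. Equation \eqref{eq:basic} becomes
\[
\big(\tfrac12|w|^2\big)'=-\la w,u'+\beta z'+qz+p+f\ra,\qquad \beta=(\log\rho^2\theta)',\quad q=\frac{\ddot\rho}{\rho\theta^2}.
\]
By (R1), $\beta\to1+q_0$ and $q\to q_0$. Let $\cE_u=\frac12|w|^2+\frac{q_0}2|z|^2+V$ and $D_u=\partial_s+u\cdot\nabla$. Then
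\begin{equation}\label{eq:energy}
\cE_u'=-\la w,u'\ra-\beta\la w,z'\ra+q_0\la z,u\ra-\la w,(q-q_0)z+f\ra+D_uV .
\end{equation}
If $p$ is bounded, (R1) gives $D_uV=O(|u|)+o(1)$. Otherwise let $x$ be the orthogonal projection of $z$ onto the hyperplane $V=0$. It is bounded and $D_uV(x)=0$, so
\begin{equation}\label{eq:DV}
D_uV(z)=\la p',z-x\ra+\la p,u(z)-u(x)\ra .
\end{equation}

First take for $u$ the Lipschitz field of Proposition \ref{prop:field}. Then $D_uV=O(1+|V|)$ and $|\cE_u'|\le C(1+|z'|^2+|\cE_u|)$. By Gronwall's lemma $\cE_u$ is bounded. This proves i), and shows that $V=-\frac12|z'|^2+O(1+|z'|)$.

Now take the field $u=o(1)$. Since $T_x\perp p$, equation \eqref{eq:DV} and (R1) give
\[
D_uV=(-\eps\log|V|+o(1))\,V+o(1).
\]
This is $o(1)$ where $V$ is bounded. Elsewhere $V\sim-\frac12|z'|^2$ and $\eps\log|V|\le\eps\log|p|+o(1)\le2q_0+o(1)$. In all cases $D_uV\le(q_0+o(1))|z'|^2+o(1)$. Integrate \eqref{eq:energy}, computing the first term with $u^h$. The last term of \eqref{eq:basic} tends to $0$ with $h$, because $d\dot\gamma$ is a finite measure on $J$. Since $\beta-q_0\to1$, we obtain ii).
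\end{proof}

A {\em frame} is a curve $(t,c,\xi,\rho,Q,\omega)$, defined for $0<t\le T$. We attach to it
\[
\theta=\frac1{2t}+\sqrt{Q+\frac1{4t^2}},\qquad W=\frac{\la\xi,z\ra}{\rho\theta^2}+\frac{Q|z|^2}{2\theta^2},\qquad\|z\|^2=|z(s)|^2+\int_{s-1}^s|z'|^2 .
\]
When $\rho\in H$, $\rho\preceq t$ and $Q=\ddot\rho/\rho$, we have $\theta\sim\rho^\dagger$. A frame is {\em $\eta$-regular} for a list if the following holds on each $s$-interval of length at most $4$, with $\eps=1/\log(1/\rho)$ and $\sigma=\omega$ evaluated at one of its points. Conditions (R1) and (R2) hold with every $o(1)$ at most $\eta$, and
\begin{gather*}
|c|\le1\le\theta,\qquad \eps^2/\eta\le\omega\le1,\qquad \rho\theta+\rho|\xi|\le\rho^{-\eta},\\
|\ddot c-\xi|+|\ddot\rho-Q\rho|\le\eta\,\omega\rho\theta^2 .
\end{gather*}

Suppose $\|z\|\le2$. A {\em grid} is an increasing sequence $(s_n)_{n\le0}$ of continuity points of $z'$, with gaps between $1$ and $4$, such that $|z'(s_n)|^2\le\int_{s_n-1}^{s_n+1}|z'|^2$. Grids exist, by choosing points in alternate unit intervals. Put
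\begin{gather*}
G_n=\int_{s_n}^{s_{n+1}}|z'|^2,\qquad A_n=\sum_{m<n}2^{m-n}G_m,\qquad B_n=\sum_{n\le m<0}2^{n-m}G_m,\\
\vs_n^2=A_n+B_n,\qquad \cE_n=\big(\tfrac12|z'|^2+W\big)(s_n)+\tfrac1{10}(A_n-B_n).
\end{gather*}

\begin{proposition}\label{prop:lyap}
There are a list, finitely many semialgebraic functions $b$ and $k>0$ of the frame, and constants $\alpha,C$ with the following property. Let
\begin{gather*}
\psi_\tau(x)=\int_0^x(|y|+\tau)^{\alpha-1}(1+|y|)^{-2\alpha}dy,\\
\Psi(s,e)=\sum_{b,k}\psi_{\omega/(k+\omega)}\Big(\frac{e-b}{k+\omega}\Big),\qquad\Psi_n=\Psi(s_n,\cE_n).
\end{gather*}
If the frame is $\eta$-regular with $\eta\le1/C$, and $\|z\|\le2$, then for $n\le-2$
\[
\Psi_{n+1}-\Psi_n\le-\frac1C\,\frac{\vs_n^2}{\vs_n+\omega}+C\eta\omega,\qquad\min_b|\cE_n-b|\le C(\vs_n+\eta\omega),
\]
where $\omega$ and $b$ are evaluated at $s_n$. Moreover $|\Psi|\le C$ and $0<\partial_e\Psi\le C/\omega$.
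\end{proposition}

\begin{proof}
The bounds on $\Psi$ are elementary. Suppose that the other assertions fail along a sequence with $C\to\infty$. On $J=[s_n,s_{n+1}]$ the frame is regular with precision $\varpi=\sqrt C\,\eta\omega=o(\omega)$. Write $\vs=\vs_n$ and $\sigma=\vs+\varpi$.

\step{Step 1.}
Call $e(s)$ a {\em level} if the frame together with $e$ is sufficiently regular with precision $\sigma$. Suppose $\cE-e=O(\sigma^2)$ at one end of $J$. We claim that the same holds at the other end, and that
\begin{equation}\label{eq:drop}
\big(\cE_{n+1}-e(s_{n+1})\big)-\big(\cE_n-e(s_n)\big)\le-\vs^2/20+o(\sigma^2).
\end{equation}
Extend the values of $z$ and $\sigma$ at that end to regular curves $z_0,\tilde\sigma$. Then $z_0',z_0''=o(\sigma)$ and $\tilde\sigma\sim\sigma$. By (R1), the function $W(s,z_0)-e=O(\sigma^2)$ changes by $o(\sigma^2)$. Apply Lemma \ref{lem:window} to
\[
(c+\rho z_0,\ \rho\tilde\sigma,\ \xi+Q\rho z_0,\ 0).
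\]
The new position $(z-z_0)/\tilde\sigma$ satisfies its hypotheses, and the new $f$ is $(z_0''+\beta z_0')/\tilde\sigma+o(1)=o(1)$. At the ends of $J$, the new energy is $(\frac12|z'|^2+W(s,z)-W(s,z_0))/\tilde\sigma^2+o(1)$. Hence $\frac12|z'|^2+W-e$ increases by at most $-G_n/3+o(\sigma^2)$. The increment of $A_n-B_n$ is at most $\frac52G_n-\frac12\vs^2$. The claim follows.

\step{Step 2.}
Let the $b$ be the centres of the list defining levels, and let $\alpha$ be its exponent in Lemma \ref{lem:ext}. Let the $k$ be its scales, together with $\omega$. Take any $e_0=\cE_n+O(\sigma^2)$, with $d$ and $l$ as in that lemma. By Step 1, any two levels through $e_0$ differ by $O(\sigma^2)$ at $s_{n+1}$. So $\delta d=O(\sigma^2)$ for every $\delta$ allowed in Lemma \ref{lem:ext} ii), that is,
\begin{equation}\label{eq:loj}
d=O(\sigma^2+\sigma e^{-\alpha|l|}).
\end{equation}
In particular $d=O(\sigma)$, which is the second inequality to be proved.

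Put $D=d+\omega$. The term of $\Psi$ given by the nearest centre and by $k$ has derivative comparable to
\[
\frac1D\min\Big(\frac D{k+\omega},\frac{k+\omega}D\Big)^{\alpha}.
\]
If $d\le\omega$, use $k=\omega$. If $\omega<d=O(\sigma^2)$, use $k=1$. Otherwise use the nearest scale and \eqref{eq:loj}. In each case $\partial_e\Psi(s_n,e_0)\gtrsim1/(\sigma+\omega)$.

\step{Step 3.}
Choose a level with $e(s_{n+1})=\cE_{n+1}$, regular with precision $\varpi$ for a larger list. This list contains $|x|^{2\alpha}$ and $\tau^{2\alpha}$ for all the arguments $x,\tau$ in $\Psi$. We have $|x\,\partial_x\psi|\le\min(|x|,1/|x|)^\alpha$ and $|\tau\partial_\tau\psi|=O(\tau^\alpha)$. So by (R2), $\Psi(s,e(s))$ changes by $o(\varpi)$ on $J$.

If $\vs\gtrsim\varpi$, then $e(s_n)\le\cE_n-\vs^2/30$ by \eqref{eq:drop}. Step 2 then gives $\Psi(s_n,\cE_n)-\Psi(s_n,e(s_n))\gtrsim\vs^2/(\vs+\omega)$. If $\vs=o(\varpi)$, both sides of this inequality are $O(\varpi^2/\omega)=o(\varpi)$. In both cases the first inequality of the proposition holds, a contradiction.
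\end{proof}

\section{Existence of leading terms}\label{sec:leading}

A {\em radius} is a germ $\rho\in H$ with $0<\rho\preceq t$. For $y$ with $y(0^+)=0$, write $y=O[\rho]$ if $\int_0^t|\dot y|^2=O(\rho\dot\rho)$, and define $o[\rho]$ likewise. For $y\in H^N$ these mean $y\preceq\rho$ and $y\prec\rho$. For $y=\gamma-c$ they mean that $\|z\|$ is bounded, or tends to $0$, as one sees by summing geometric series in $s$. Clearly $\gamma=O[t]$. In this section $c\in H^N$ and $c\preceq t$.

\step{How regularity is checked.}
Given a set $\cU$ of radii, consider the convex ring of germs bounded by some $\rho^{-m}$ with $\rho\in\cU$. Let $H_0\supset\R(t)$ be a field of representatives. The maximal ideal is closed under derivation, so we may replace $c$ by its representative. We let $\xi$ be that of $\ddot c$.

Our frames consist of elements of $H_0$ followed by a few other functions $x_j$. Suppose we have a divisible group of positive {\em monomials}, containing $H_0^{>0}$, each of which is regular with precision $\omega$ and converges uniformly in $[0,\infty]$. Call a function {\em simple} if it is zero, or a monomial times a factor which converges uniformly to a non-zero constant and has two derivatives $o(\omega)$. Simple functions are regular. A sum of two of them is simple unless their quotient tends to $-1$. By Theorem \ref{thm:prep} and induction on $j$, all functions of a list are simple provided $x_j-b$ is simple for each centre $b$ that occurs. Only finitely many monomials intervene.

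For finitely many given $k\in H^{>0}$, every sufficiently slow germ $\ell\to+\infty$ in $H$ has two properties:
\begin{equation}\label{eq:slow}
\log k\succ\ell\ \text{ or }\ k^\dagger\prec\dot\ell/\ell^2;\qquad\log|k\dot\ell|\succ\ell .
\end{equation}
For the second, choose $m\succ1$ such that $m/k$ and $1/(mk)$ are both integrable or both not. As $\dot\ell/\ell^2$ is integrable and $\dot\ell$ is not, it suffices to take $\ell\prec\log m$. We also note that
\begin{equation}\label{eq:far}
\Lambda\succ\ell\ \Longrightarrow\ e^{-|\Lambda|/4}\dot\Lambda\prec\dot\ell/\ell^2 .
\end{equation}

\begin{proposition}\label{prop:conv}
If $\gamma-c=O[\rho]$, then $\gamma-c-\rho z_0=o[\rho]$ for some $z_0\in\R^N$.
\end{proposition}

\begin{proof}
Scale $\rho$ so that $\|z\|\le1$, and take $\cU=\{\rho\}$. Replace $\rho$ by its representative, and let $Q,\omega$ be those of $\ddot\rho/\rho$ and $|\dot\ell|/(\ell^2\rho^\dagger)$. The monomials $k\omega^j$, $k\in H_0$, satisfy (R1) by l'Hospital's rule. The coefficients $k$ that intervene do not depend on $\ell$. So for slow $\ell$ the monomials satisfy (R2) by \eqref{eq:slow} and \eqref{eq:far}, and tend to $0$ or $\infty$ when $j\ne0$. Thus the frame is $\eta$-regular for small $T$. Now $\sum\omega(s_n)<\infty$ and $\Psi$ is bounded, so Proposition \ref{prop:lyap} gives
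\begin{equation}\label{eq:sum}
\sum_n\vs_n<\infty .
\end{equation}
Hence $z$ converges and $G_n\to0$.
\end{proof}

\begin{proposition}\label{prop:lead}
If the germ $\gamma-c$ is not zero, there are a radius $\rho$ and $z_0\neq0$ with $\gamma-c-\rho z_0=o[\rho]$.
\end{proposition}

\begin{proof}
Let $\cU$ be the set of radii with $\gamma-c=O[\rho]$. Suppose the assertion is false. By Proposition \ref{prop:conv}, $\gamma-c=o[\rho]$ for all $\rho\in\cU$. We shall interpolate between radii on the two sides of the cut defined by $\cU$ until we touch $\gamma-c$, as in the construction of proximate orders for entire functions.

\step{Step 1: choice of an origin.}
Order the variables of a frame as $(t,c,\xi),\rho,Q,\omega$. The centres $b$ for $Q$ are semialgebraic functions of $\rho$ over $H_0$. An element $\rho$ in the cut generates an extension of $H_0$ of transcendence degree one with a larger value group. So there is $a_b\in H_0$ such that, near the cut, $b-a_b$ is zero or is $\sim k\rho^i$ with $i\neq0$. Add the functions $b-a_b$ to the list.

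For a radius $g$, let $\cV$ be the upward closure in $H$ of $\log(\cU/g)$. It is invariant under adding bounded germs. One of the following holds.
\begin{itemize}
\item[(A)] For some unbounded $h_\sharp$ and all real $\delta>0$, the cut separates $(1+\delta)h_\sharp$ from $(1-\delta)h_\sharp$.
\item[(B)] $\cV$ is invariant under positive real factors, and some unbounded $h_\sharp$ lies between $0$ and the cut. This includes $\cV=H$, with $h_\sharp<0$.
\item[(C)] $\cV$ consists of the germs tending to $+\infty$, or of those bounded below.
\end{itemize}
For $\rho=ge^h$ we put $Q=\ddot\rho/\rho$ and
\begin{equation}\label{eq:mu}
\mu=Q-\ddot g/g=\dot h\,(2g^\dagger+\dot h+\dot h^\dagger).
\end{equation}
If $\rho$ is a radius and $h$ is unbounded, then $\mu\asymp\dot h\max(\rho^\dagger,g^\dagger)$. Let $\mu_\sharp$ be the value of $\mu$ for $h_\sharp$.

Start with $g=t$. If we are in case (A) and $\mu_\sharp\sim a_b-\ddot g/g$ for some $b$, replace $g$ by a positive solution $\tilde g\prec\sqrt t$ of $\ddot{\tilde g}=a_b\tilde g$. Then $\log(\tilde g/g)\sim h_\sharp$. So any later $\mu_\sharp$ is $\prec$ the present one, and no $a_b$ is used twice. We repeat until the process stops, and fix $g$. Note that $\ddot g/g\in H_0$.

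\step{Step 2: the interpolation.}
Choose a large number $L$ and put $\kappa=L^{-3/2}$. Then choose $h_0\in\cV$ and $h_1\notin\cV$ close to the cut, and then a small $T$. In this proof $o(1)$ refers to these successive choices, as $L\to\infty$. Closeness means that any given germ is eventually separated from both $h_0$ and $h_1$, on the same side, by more than any given function of $L$.

In cases (A) and (B), $h_0$ and $h_1$ are unbounded and of the same sign, and we put $h_\flat=\min(|h_0|,|h_1|)$. If $\cV=H$, we put $1/\dot h_1=0$ and $h_\flat=|h_0|$. In case (C), $(h_0,h_1)$ is $(\ell,m-1/\ell)$ or $(-m+1/\ell,-\ell)$, with $m$ a large constant and $\ell$ slow, and we put $h_\flat=\ell$.

Define $h$ on $(0,T]$ by
\[
h(T)=h_0(T),\qquad\frac1{\dot h}=\frac{1-\chi}{\dot h_0}+\frac\chi{\dot h_1}.
\]
Here $\chi$ has values in $[0,1)$ and compact support in $(0,T)$, and its first three derivatives with respect to $\log h_\flat$ are bounded by $1$. We call such an $h$ a {\em profile}. It is monotone, lies between $h_1$ and $h_0$, and equals $h_0$ plus a constant near $0$. We also allow {\em bumped profiles} $h+\chi_1(|h-h(t_*)|/L)$, modified only for $t_*\le t\le T$, where $\chi_1\ge0$ is a fixed smooth bump on $(0,1)$ with maximum $1$. To each of these we attach the frame with $\rho=ge^h$ and $\omega=\kappa|\mu|/\theta^2$.

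\step{Step 3: these frames are $o(1)$-regular, uniformly.}
Consider first cases (A) and (B). For a profile, $\dot h_\flat/\dot h$ is a combination of two bounded germs with weights $\chi,1-\chi$. Its derivative is therefore $O(\dot h_\flat/h_\flat)$, so that $(\dot h/\dot h_\flat)^\dagger=O(\dot h/h_\flat)$. A bump adds $O(\dot h/L^2)$. Also $(\dot h_\flat/\dot h_\sharp)^\dagger\prec\dot h_\flat$. The next two $s$-derivatives obey the same bounds. With \eqref{eq:mu} this gives $\theta\sim\rho^\dagger$ and $\omega\asymp\kappa|h'|$. For $\Theta=\log(\mu/\mu_\sharp)$ it gives
\[
|\Theta'|+|\Theta''|=o(\omega),\qquad\Theta=o(1)\text{ in case (A)},\qquad\Theta=o(h)\text{ in case (B)};
\]
the last estimate is obtained by integrating from $T$.

A monomial $\Xi=k\rho^i|\mu|^j$ has $\log\Xi=\Lambda+ih+j\Theta$, with a fixed $\Lambda\in H$. There are three possibilities.

1) $h=o(\Lambda)$ and $\dot h=o(\dot\Lambda)$. Then $|\log\Xi|\ge|\Lambda|/2$. Condition (R2) holds, because $e^{-|\Lambda|/4}\dot\Lambda$ is integrable while $|\dot h|\gtrsim|\dot h_\flat|$ is not.

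2) $i=0$, $\Lambda$ is bounded, and either $j=0$ or we are in case (A). Then $\Xi$ converges to a positive constant, with two derivatives $o(\omega)$.

3) In all other cases the first two derivatives of $\log\Xi$ are $O(|h'|)$. We claim that $\Xi$ tends to $0$ or $\infty$ faster than any given power of $\kappa$, which gives (R2). In case (A) with $i\ne0$, this is the separation of $h$ from $-\Lambda/i$. In case (B) with $i\neq0$, we have $\log\Xi\sim ih$. In case (B) with $i=0\ne j$, solve $|\lambda|(g^\dagger+|\lambda|)=k^{-1/j}$ in $H$. All positive multiples of a primitive of $\lambda$ lie on one side of the cut, so $\dot h/\lambda$ tends to $0$ or $\infty$. In the remaining cases $\log\Xi=\Lambda+o(1)$ with $\Lambda$ unbounded.

In case (C), $|\dot h|$ lies between $|\dot\ell|/\ell^2$ and $|\dot\ell|$, up to a factor $1+o(1)$. Again $\theta\sim\rho^\dagger$ and $\omega\asymp\kappa|h'|$. Unless $j=0$ and $kg^i\asymp1$, \eqref{eq:slow} shows that $\log\Xi=\Lambda+O(\ell)$ with $\Lambda\in H$, $\Lambda\succ\ell$. The remainder has two derivatives bounded by $|\ell'|$ times a power of $\ell$, so \eqref{eq:far} gives (R2). If $j=0$ and $kg^i\asymp1$, then $\log\Xi$ is $ih$ plus a bounded germ with derivative $o(\omega)$. As $|h|\ge m-2$, (R2) holds again.

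Condition (R1) is multiplicative, and holds for $\rho$ since $\theta\sim\rho^\dagger$. For $k$ and $\mu$ there are two possibilities. Either $\log\rho\sim\log\rho_*$ and $\theta\sim\rho_*^\dagger$ for a fixed radius $\rho_*$, and l'Hospital's rule applies. Or we are in case (B) with $g=t$ and $\log t=o(h)$, and both sides of (R1) tend to $0$. The other conditions of $\eta$-regularity follow from $|h'|\ge\eps^{3/2}$ and the choice of $H_0$.

We also admit powers of $\kappa$ as factors of monomials. The differences $\rho-b$ and $\omega-b$ are simple, because $\rho/b$ and $\omega/b$ tend to $0$ or $\infty$. Finally
\[
Q-b=(\ddot g/g-a_b)+\mu-(b-a_b).
\]
The last term has a non-zero exponent of $\rho$, so it cannot cancel the others. The first two do not cancel, by Step 1. Thus all functions in the list are simple.

\step{Step 4: $\Psi_n$ almost decreases.}
Suppose $\|z\|\le2$. By Step 3, each $\Psi(s,b)$ converges uniformly to a constant. By Proposition \ref{prop:lyap}, $\Psi_n$ can increase only when $\vs_n=o(\omega)$, and then only by $o(1)$. At such a step $\cE_n-b=o(\omega)$ for some $b$, so $\Psi_n$ is within $o(1)$ of one of finitely many constants. Consequently
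\begin{equation}\label{eq:mono}
\Psi_{n'}\le\Psi_n+o(1)\qquad\text{for all }n<n' .
\end{equation}

\step{Step 5: the contradiction.}
Consider all profiles with $\|z\|\le1$, each with a grid; $h_0$ is one of them. Let $\Psi^*$ be the supremum of their values $\limsup_{n\to-\infty}\Psi_n$. Choose one of them, and an index $n_0$, with $\Psi_{n_0}\ge\Psi^*-o(1)$. For this profile $\|z\|\to0$ as $t\to0$.

Add to $\chi$ a new plateau, supported very near $0$. If the plateau is long and its height is close to $1$, then $\|z\|$ exceeds $1$ somewhere. This follows from $h_1\notin\cV$; if $\cV=H$, it follows because $\rho$ becomes arbitrarily small at a fixed time where $\gamma\ne c$. Lower the height until $\|z\|\le1$ everywhere, with equality at some time $t_*$ in the modified range. Call the new profile $h$.

Fix $t_1>0$. As the plateau moves to $0$, we have $|h(t_*)-h(t_1)|\to\infty$. This is clear if $h_0$ is unbounded; otherwise it holds because $\|z\|$ has grown from nearly $0$ to $1$. So the interval
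\[
I=\{t\ge t_*:\ |h(t)-h(t_*)|\le L\}
\]
can be placed as near $0$ as we wish. Let $\tilde h$ be $h$ with a bump on $I$, and let $\tilde z$ be the corresponding position.

Keep the grids unchanged away from the modifications. A modification $m$ steps away changes $\cE_n$ by $O(2^{-m})$. So for both $h$ and $\tilde h$ we have $\Psi_{n_0}\ge\Psi^*-o(1)$ and $\limsup\Psi_n\le\Psi^*$. By \eqref{eq:mono}, $\Psi_n=\Psi^*+o(1)$ for all $n\le n_0$. On $I$ we have $\sum\omega\asymp\kappa L=o(1)$. Proposition \ref{prop:lyap} then gives $\sum\vs_n=o(1)$ on $I$, for both frames. Hence $z$ and $\tilde z$ stay within $o(1)$ of the same unit vector on $I$. But $\tilde z=z/e$ at the top of the bump. This is a contradiction.
\end{proof}

\section{Main result: geodesics belong to Hardy fields}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\cS$ be a finite partition of $\R^N$ into semialgebraic $C^1$ submanifolds, and let $\gamma$ be an $\cS$-geodesic on $(0,t_0)$. The germs at $0^+$ of its coordinates belong to every maximal Hardy field.
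\end{theorem}

We first show that good approximations of $\gamma$ nearly satisfy an equation with a semialgebraic generating function.

\begin{lemma}\label{lem:gen}
There are finitely many semialgebraic functions $F(x,r,\xi)$ with the following property. Let $c\in H^N$ and $\gamma-c=O[\rho]$. Let $\theta=\rho^\dagger$, and let $\phi\in H$ be non-integrable with $0<\phi\prec1/t$. Then one of the $F$ is $C^1$ near a point $(x,r,\xi)\in H^{2N+1}$ at which
\begin{gather*}
x-c\preceq\rho,\qquad r\asymp\rho\phi/\theta,\qquad\xi-\ddot c-(\ddot\rho/\rho)(x-c)\preceq r\theta^2,\\
\partial_xF+\xi\preceq r\theta^2,\qquad\partial_rF\preceq r\theta^2,\qquad\partial_\xi F\preceq r .
\end{gather*}
\end{lemma}

\begin{proof}
Let the $F$ be the centres, for the variable $E$, of the list in Lemma \ref{lem:window}. Use the frame of Proposition \ref{prop:conv}, and put $\sigma=\phi/\theta$. By \eqref{eq:sum} we have $\vs_n\le\sigma$ along a sequence of grid times tending to $0$. There the frame is regular with precision $\sigma$. At such a time consider the box
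\[
|x-\gamma|\le\rho\sigma,\qquad\rho\sigma\le r\le2\rho\sigma,\qquad|\xi-\ddot c-Q(\gamma-c)|\le\rho\sigma\theta^2 .
\]
Take any point of the box. By Lemma \ref{lem:ext}, extend $(x-c)/\rho$, $r$ and $(\xi-\ddot c-Q(x-c))/(r\theta^2)$ to regular curves, with $\ddot c$ replaced by its representative. Then extend $E=\la\xi,\gamma-x\ra$ over $(x,r,\xi)$. Lemma \ref{lem:window} i) applies to $(x,r,\xi,E)$. So any two such extensions of $E$ differ by $O(r^2\theta^2)$ at the next grid time. By Lemma \ref{lem:ext} ii), with precision $1$,
\[
\min_F|F(x,r,\xi)-\la\xi,\gamma-x\ra|=O(r^2\theta^2)
\]
uniformly on the box.

For one $F$ this bound holds on a fixed proportion of the box. A bounded semialgebraic function of bounded complexity has bounded variation on lines, hence a bounded gradient at some $C^1$ point of such a set. After rescaling, this gives the stated estimates, with a fixed constant, at arbitrarily small times. They are semialgebraic conditions with coefficients in the real closed Hardy field $H$. By Tarski's principle they have a solution in $H$.
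\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $\gamma\notin H^N$. Each $c\preceq t$ in $H^N$ has an error $\rho(c)$, given by Proposition \ref{prop:lead}. The set $\cR$ of these errors has no least element for $\preceq$. So one coordinate of $\gamma$, say the first, is approximated to within all $\rho\in\cR$ by no element of $H$.

\step{Step 1: a limit point.}
We use the following identity. If $x=c+\rho z$ with $z\preceq1$, $\theta=\rho^\dagger$ and $\beta=2+\dot\theta/\theta^2\asymp1$, then
\begin{equation}\label{eq:acc}
\ddot x-\ddot c-\frac{\ddot\rho}\rho(x-c)=\rho\theta\Big(\beta\dot z+\frac d{dt}\frac{\dot z}\theta\Big).
\end{equation}
By \eqref{eq:int} this is $\prec\rho\theta\phi$ for every non-integrable $\phi$.

Apply Lemma \ref{lem:gen} to smaller and smaller $\rho(c)$ and $\phi$, and pass to an ultrapower $R$ of the valued differential field $H$. We obtain $\rho_\infty\prec\cR$, a non-integrable $\phi$ below all those of $H$, and a point $(x,r,\xi)$. Put $A=\partial_xF+\xi$ and $B=\partial_\xi F$. Replace $x,\xi,F$ by the elements $x+B$, $\xi-A$, $F-\la\xi,B\ra$ of $R$. Then $x-c\preceq\rho(c)$ for all $c$, and $\xi-\ddot x\preceq\dot\rho_\infty\phi$ by \eqref{eq:acc}. The chain rule gives, for every derivation $\delta$ of $R$ over $H$,
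\begin{equation}\label{eq:logform}
\la\xi,\delta x\ra+\delta F=\sum_jg_j\frac{\delta f_j}{f_j},\qquad g_j\preceq\rho_\infty^2\phi^2 .
\end{equation}
Here the $f_j$ are $r$ and the non-zero coordinates of $B$.

\step{Step 2: a coarser valuation.}
Let $\fw=\{f\in R:f\prec\cR\}$. We define $\varrho$ and a convex ring $\cO$, with maximal ideal $\fm$, in two cases.

{\em Case I: for some $\varrho\in\cR$, each $\rho\in\cR$ admits $\tilde\rho\in\cR$ with $\tilde\rho/\varrho\preceq(\rho/\varrho)^2$.} Let $\cO$ consist of the elements $\preceq\varrho/\rho$ for some $\rho\in\cR$. Then $\fw=\fm\varrho$.

{\em Case II: otherwise.} Each $\tilde\rho\in\cR$ then admits $\rho\in\cR$ with $(\rho/\rho_\infty)^2\prec\tilde\rho/\rho_\infty$. Put $\varrho=\rho_\infty$. Then $\cO=\fw/\varrho$ is a ring.

In both cases $\fw$ is an $\cO$-module with $\fm\varrho\subset\fw\subset\cO\varrho$, and
\begin{equation}\label{eq:margin}
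\text{for each }m\in\fm,\quad m\rho\in\fw\ \text{ for all small enough }\rho\in\cR .
\end{equation}
In Case I, $\rho=\varrho$ is always small enough.

Let $y$ be a tuple in $R$ that can be approximated from $H$ to within each $\rho\in\cR$. Go through its coordinates in order. Call one {\em bound} if it lies within $\fm\varrho$ of the real closure of the field generated over $H$ by the earlier free ones, and {\em free} otherwise. The free coordinates $y_l$ are algebraically independent. We claim that, in the real closure of the field they generate,
\begin{equation}\label{eq:cauchy}
\partial f/\partial y_l\in\cO f/\varrho .
\end{equation}
Argue by induction, with last variable $y_k$. By \eqref{eq:static} it suffices to treat $f=y_k-b$, with $b$ depending on the earlier variables. As $f\notin\fm\varrho$, the case $l=k$ is clear. For $l<k$, subtract from $b$ an approximation of $y_k$. The induction hypothesis gives $\partial_lb\in\cO(|f|+\rho)/\varrho$ for each $\rho\in\cR$. If $f\notin\fw$, choose $\rho\preceq f$. If $f\in\fw$, then $\partial_lb\in\cO\rho/\varrho$ for all $\rho$. This forces $\partial_lb\in\cO\subset\cO f/\varrho$; otherwise apply \eqref{eq:margin} to $m=|\partial_lb|^{-1/2}$. The claim is proved.

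\step{Step 3: the tangential force.}
Let $u=(u_1,\dots,u_k)$ be the free coordinates of $x$, and let $K$ be the real closure of $H(u)$. Write $x=S+\nu$, with $S\in K^N$ and $\nu\in(\fm\varrho)^N$, where the free coordinates of $S$ are $u$. The matrix $\partial S=\partial S/\partial u$ has entries in $\cO$, by the argument just given, and $(\partial S)^T\partial S\ge I$.

Fix an approximation $c$, with error $\rho$, and put $\theta=\rho^\dagger$. In Case I take $\rho=\varrho$. In Case II all small $\rho\in\cR$ have comparable logarithms. We take $\rho$ among these, and so small that $\rho(|\nu|/\varrho)^{1/2}\in\fw$, and that $\rho|\log\rho|^{-1/2}\in\fw$ if $\log\rho\notin\cO$. Both conditions are automatic in Case I. In both cases each element of $\theta\cR$ dominates the derivative of some element of $\cR$; in Case I this follows from \eqref{eq:int}. So derivation maps $\fw$ into $\theta\fw$, and $\dot x/\theta$ can be approximated from $H$ to within each element of $\cR$.

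Put $Q=\ddot\rho/\rho$ and
\[
\pi=\xi-\ddot c-Q(x-c),\qquad U=F+\la\ddot c,x-c\ra+\tfrac Q2|x-c|^2 .
\]
Then $\pi$ equals \eqref{eq:acc} modulo $\theta\phi\fw$, and $\pi\preceq\rho\theta\phi$. The left side of \eqref{eq:logform} is $\la\pi,\delta x\ra+\delta U$. So if $\delta f\in\cO f$ for the $f_j$ and for the coordinates of $\nu$, then
\begin{equation}\label{eq:virial}
\la\pi,\delta S\ra+\delta U\in\varrho\,\theta\phi\,\fw .
\end{equation}

Adjoin to $K$ first $U$, and then the $f_j$ and $\nu$, one element at a time, and apply \eqref{eq:static} at each step. Let $e\in K$ be the centre nearest to $U$, or $e=U$ if $U\in K$. Let $\delta:K\to R$ be a derivation over $H$ with $\delta f\in\cO f$ on $K$. It extends to a derivation for which \eqref{eq:virial} holds, and we may prescribe either $\delta(U-e)=0$ or $\delta(U-e)=U-e$. We use the first choice with $\delta=\varrho\,\partial/\partial u_l$, which is allowed by \eqref{eq:cauchy}. This gives $\la\pi,\partial_lS\ra+\partial_le\in\theta\phi\fw$. Hence
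\begin{equation}\label{eq:force}
(\partial S)^T\pi\in K^k+(\theta\phi\fw)^k .
\end{equation}

\step{Step 4: an approximate differential equation.}
We claim that, after possibly enlarging $K$, it is the real closure of $H(y)$ for a tuple $y$ satisfying \eqref{eq:cauchy} and
\begin{equation}\label{eq:ode}
\dot y_l\in K+\phi\fw .
\end{equation}
Since $\theta|\log\rho|^{-3/2}$ is integrable, it is $\prec\phi$.

Suppose first that $\log\rho\notin\cO$. In \eqref{eq:acc} we have $\dot z/\theta\prec1/\log\rho$, so the derivative of $\dot z/\theta$ is $\prec\phi|\log\rho|^{-1/2}$. Thus $\pi\equiv\beta\theta\rho\dot z$ modulo $\theta\phi\fw$. Now $\rho\dot z$ is the sum of $\partial S\,\dot u$, an element of $K^N$, and $\rho\frac d{dt}(\nu/\rho)$. The last term lies in $\phi\fw$, by \eqref{eq:int} and the choice of $\rho$. So \eqref{eq:force} gives \eqref{eq:ode} with $y=u$.

Suppose next that $\log\rho\in\cO$, so that $\theta\fw=\phi\fw$. Enlarge $K$ by the free coordinates $y$ of $(x,\dot u/\theta)$. Then $\dot u\equiv v$ modulo $\theta\fw$, for some $v\in K^k$. We have $\ddot x=\partial S\,\ddot u+\Gamma(\dot u)+\ddot\nu$, where $\Gamma$ is a quadratic polynomial over $K$. Its first derivatives at $\dot u$ are $2\frac d{dt}\partial S\in\theta\cO$, and its second derivatives lie in $\cO/\varrho$. Hence $\Gamma(\dot u)-\Gamma(v)$, $\ddot\nu$ and $Q\nu$ lie in $\theta^2\fw$. Now \eqref{eq:force} gives $\ddot u_l\in K+\theta^2\fw$, and \eqref{eq:ode} follows.

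\step{Step 5: conclusion.}
Let $D$ be the derivation of $K$ which extends $d/dt$ on $H$ and maps each $y_l$ to an element of $K$ within $\phi\fw$ of $\dot y_l$. By \eqref{eq:cauchy},
\begin{equation}\label{eq:close}
Df-\dot f\in\phi\,(\fw/\varrho)f\qquad(f\in K).
\end{equation}
The field $K$ has finite transcendence degree over $H$. So $P(S_1)=0$ in $(K,D)$ for some differential polynomial $P\ne0$ over $H$. Also $S_1$ has no best approximation in $H$, since $S_1-x_1\in\fw$. Let $a,g,\phi_0$ be given by Theorem \ref{thm:ADH}. Then $g\notin\fw$.

Let $\mathfrak i=\{f\prec1\}$ in Case I, and $\mathfrak i=\fm$ in Case II. By \eqref{eq:int}, \eqref{eq:close} and $\phi\preceq\phi_0$, the derivation $\phi_0^{-1}D$ preserves $K\cap\mathfrak i$. In both cases there is an approximation $\tilde c$ with $\rho(\tilde c)/g\in\mathfrak i$. So
\[
Y=\frac{S_1-a}g=\frac{\tilde c_1-a}g+\frac{S_1-\tilde c_1}g
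\]
is the sum of a bounded element of $H$ and an element of $K\cap\mathfrak i$. All its derivatives under $\phi_0^{-1}D$ are therefore bounded. By Theorem \ref{thm:ADH}, $P(a+gY)\neq0$. This contradicts $P(S_1)=0$.
\end{proof}

\appendix
\section{Finiteness of breaks, billiards and total curvature}\label{app}

\begin{corollary}\label{cor:main}
An $\cS$-geodesic defined on a bounded interval consists of finitely many analytic arcs. It has finite total curvature and one-sided tangents everywhere, including at its ends. The times at which it lies in a given semialgebraic set form finitely many points and intervals.
\end{corollary}

\begin{proof}
Definition \ref{def:geod} is invariant under translations and time reversal. By compactness it suffices to work on one side of a point in the closure of the interval, say at $0^+$. There $\gamma\in H^N$. So every polynomial has a constant sign along $\gamma$ near $0$, which proves the last assertion. The coordinates of $\dot\gamma$ are bounded elements of $H$, hence monotone near $0$. This gives the tangents and the total curvature. Finally, near $0$ the curve is $C^2$ and lies in one Nash submanifold of a piece of $\cS$. Its acceleration is normal to this submanifold, so it is an analytic geodesic of it.
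\end{proof}

To obtain Theorem \ref{thm:simple}, take $M$ as one piece of $\cS$. The Fubini--Study metric is induced, up to a constant factor, by the real algebraic embedding $[v]\mapsto vv^*/|v|^2$ into Hermitian matrices.

To obtain Corollary \ref{cor:billiard}, take $\cS$ compatible with the boundary of the table. Before its collisions first accumulate, a trajectory is an $\cS$-geodesic, since each jump of velocity is normal to the boundary. By Corollary \ref{cor:main} they cannot accumulate. The same holds if the trajectory is continued through edges and corners by any rule that preserves its speed and its tangential velocity.

The bounds in these statements depend on the geodesic, as they must in view of \cite{GL}.

\end{document}
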